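\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ext}{{\textstyle\bigwedge^2}}
\newcommand{\epi}{\twoheadrightarrow}

\title[Abelian-by-polycyclic groups]{Finite presentability and condensation for abelian-by-polycyclic groups}
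\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finitely generated extensions of an abelian $p$-group $A$ by a polycyclic group are finitely presentable. They are the groups which are nilpotent-by-(nilpotent of class at most 2)-by-finite and for which the exterior square of $A$ is a finitely generated module. We express the second condition by means of Bieri--Strebel invariants of explicit subgroups; in this form the criterion is sufficient for arbitrary abelian $A$. In addition, we prove that an extension of an abelian $p$-group which satisfies the first condition but not the second is a condensation point in the space of marked groups.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Hal54}, P.~Hall proves that a finitely generated group $G$ with an abelian normal subgroup $A$ and a polycyclic quotient $Q=G/A$ satisfies max-n, the maximal condition on normal subgroups. Such a group need not have a finite presentation, and one would like to read off from the module $A$ whether it does. For abelian $Q$ this was achieved by Bieri and Strebel \cite{BiSt80}: $G$ is finitely presentable exactly when a certain set of characters of $Q$ contains no antipodal pair. Bieri, Cornulier, Guyot and Strebel \cite[Cor.~6.15]{BCGS} added that the metabelian groups failing this test are \emph{condensation groups}, that is, lie in the perfect kernel of the space of marked groups.

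For non-abelian $Q$, the known necessary conditions and the known sufficient ones do not meet. On one side, Brookes, Roseblade and Wilson \cite{BRW97}, Brookes and Groves \cite{BrGr95,BrGr00} and Brookes \cite{Bro00} found strong restrictions on the finitely presentable groups. On the other side, Robinson and Strebel \cite{RoSt82} constructed finitely presentable examples which are not nilpotent-by-abelian-by-finite, and Strebel \cite{Str12} gave a sufficient condition for nilpotent $Q$; see also \cite{GrSt14}. For Lie algebras, Bryant and Groves \cite{BrGr99} solved the corresponding problem completely, in terms of the tensor square of $A$.

In this paper we close the gap for groups when $A$ is a $p$-group.

\subsection{The criterion}
Let $G$ be finitely generated, with $A$ abelian and normal and $Q=G/A$ polycyclic-by-finite. We call $G$ \emph{admissible} if it is nilpotent-by-(nilpotent of class at most 2)-by-finite. By a theorem of Brookes \cite{Bro00}, \emph{if $G$ is finitely presentable then it is admissible}.

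\begin{theorem}\label{main}
Let $G$ be a finitely generated group with an abelian normal $p$-subgroup $A$ such that $Q=G/A$ is polycyclic-by-finite. Then $G$ is finitely presentable if, and only if, it is admissible and $\ext A$ is a finitely generated $\Z Q$-module under the diagonal action.
\end{theorem}

In view of Brookes' theorem, this is contained in the next result. Following \cite{BCGS}, we say that $G$ is of \emph{extrinsic condensation} if the kernel of every epimorphism from a finitely presentable group $P$ onto $G$ contains uncountably many normal subgroups of $P$.

\begin{theorem}[\S\ref{ssec:conclusion}]\label{dich}
Let $G$ be as in Theorem \ref{main} and admissible. The following statements are equivalent:
\begin{enumerate}[(i)]
\item $G$ is finitely presentable;
\item $G$ is of type $\mathrm{FP}_2$;
\item $\ext A$ is a finitely generated $\Z Q$-module;
\item $A$ is tame, in the sense of Definition \ref{def:tame};
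\item $G$ is not a condensation group.
\end{enumerate}
If they fail, $G$ is of extrinsic condensation.
\end{theorem}

\subsection{Tame modules}
Every admissible group has a normal subgroup of finite index which contains $A$ and is in \emph{standard form} (\S\ref{ssec:standard}). By this we mean that there is a nilpotent normal subgroup $F\supseteq A$ whose quotient $\Gamma$ is torsion-free nilpotent of class at most 2. Let $C$ be the isolator of $[\Gamma,\Gamma]$ in $\Gamma$. It is central, and $\Gamma/C$ is free abelian.

A \emph{character} is a non-zero homomorphism to $\R$. Let $x$ be an element of a $\Z H$-module. A character $\chi$ of $H$ is \emph{good} for $x$ if $x$ is an integral combination of elements $hx$ with $\chi(h)>0$, and \emph{bad} otherwise. For abelian $H$, the good characters make up the Bieri--Strebel invariant of $\Z Hx$. A pair $(x_1,x_2)$ is \emph{tame over $H$} if there is no character $\chi$ of $H$ such that $\chi$ is bad for $x_1$ and $-\chi$ is bad for $x_2$.

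A $\Z\Gamma$-module is \emph{prime} if it is non-zero and cyclic, and all its non-zero submodules have the same annihilator. The module $A$ has a finite series with prime factors.

\begin{definition}\label{def:tame}
Let $B_1=\Z\Gamma b_1$ and $B_2=\Z\Gamma b_2$ be prime modules. Let $K_i$ be the kernel of the action of $C$ on $B_i$, let $N$ be the isolator of $K_1K_2$ in $C$, and put
\[
W=\{g\in\Gamma\mid [g,\Gamma]\subseteq N\}.
\]
The pair $(B_1,B_2)$ is \emph{tame} if $(b_1,b_2)$ is tame over $\Gamma$ and over $W$. The module $A$ is \emph{tame} if it has a series with prime factors, any two of which, equal or not, form a tame pair.
\end{definition}

For abelian $\Gamma$ this is the condition of \cite{BiSt80}. In general it is modelled on Strebel's condition \cite{Str12}, which involves the layers of a central series. The difference is that $W$ varies with the pair of factors. One half of our criterion needs no assumption on $A$.

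\begin{theorem}[\S\ref{ssec:fp}]\label{suff}
Let $G$ be admissible, with $A$ any abelian group. If $A$ is tame, then $G$ is finitely presentable.
\end{theorem}

The proof starts from the geometric lemma of \cite{BiSt80}. A doubling argument in the Malcev completion of $\Gamma$ then deals with non-split extensions.

The converse rests on Proposition \ref{key}: finite generation of $B_1\otimes B_2$ descends from $\Gamma$ to its subgroup $W$. This is a statement about modules over quantum tori. It is in the spirit of the dimension theory of \cite{McPe88,BrGr00,Bro00}, and we prove it directly with Dieudonn\'e determinants. The condensation statement also uses the splitting theorem of \cite{BCGS}, which on its own does not suffice here (Example \ref{ex1}).

We have not settled the case of arbitrary $A$. There, condition (iii) is too weak even for metabelian groups \cite{BaSt76}, and we do not know whether (iv) is necessary.

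\begin{problem}
Does the converse of Theorem \ref{suff} hold for every $A$? A test case is $A\rtimes\Gamma$, where $\Gamma=\langle x,y\rangle$ is the Heisenberg group, $z=[x,y]$, and $A$ is the cyclic module with relators $3z-2$ and $1+x+y$. Are the non-admissible groups all condensation groups?
\end{problem}

\section{Preliminaries}

\subsection{Hall's theorems and the standard form}\label{ssec:standard}
Modules are left modules, and groups act diagonally on tensor products unless we say otherwise. We use two results of Hall \cite{Hal54,Hal59}; see also \cite[Ch.~4]{LeRo04}. Let $Q$ be polycyclic-by-finite.
\begin{itemize}
\item If $S$ is a commutative noetherian ring, then $S[Q]$ is noetherian. A finitely generated extension of an abelian group by $Q$ satisfies max-n.
\item (Generic freeness.) If $S$ is a principal ideal domain, every finitely generated $S[Q]$-module has a free $S$-submodule whose quotient is torsion and involves only finitely many primes of $S$.
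\end{itemize}

Let $G$ be admissible. It has a normal subgroup $G_0$ of finite index with $\gamma_3(G_0)$ nilpotent, and $F=A\gamma_3(G_0)$ is nilpotent by Fitting's theorem. Choose $G_1$ normal of finite index in $G$, with $F\le G_1\le AG_0$ and $G_1/F$ torsion-free. Then $G_1$ is in standard form.

\subsection{Prime modules}
Let $G$ be in standard form. As $F$ is nilpotent, $A$ has a finite series whose factors are $\Z\Gamma$-modules. In a non-zero $\Z\Gamma$-module, choose a non-zero submodule with maximal annihilator; its non-zero cyclic submodules are prime. So the series can be refined to a finite one with prime factors.

If an element of $\Z\Gamma$ acts on a prime module $B$ as a module endomorphism, it is zero or injective on $B$. In particular, the image of $\Z C$ in $\operatorname{End}B$ is a domain over which $B$ is torsion-free, and a prime module which is a $p$-group has exponent $p$.

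\subsection{Dense chains}\label{ssec:dense}
A \emph{dense chain} in a module is a chain of submodules order-isomorphic to $\Q$. Taking unions over cuts, one gets from it uncountably many submodules. The modules with no dense chain are those having Krull dimension \cite[Ch.~6]{McRo01}. This class contains the noetherian modules and is closed under submodules, quotients and extensions. A module over a group ring belongs to it if, and only if, its restriction to a normal subgroup of finite index does \cite[\S10.1]{McRo01}.

\section{Finitely linked modules and finite presentations}

\subsection{Finitely linked pairs}
Let $B_1,B_2$ be abelian groups. Call a subset $\cC\subseteq B_1\times B_2$ \emph{closed} if all its rows and columns are subgroups. The model is the set of commuting pairs, when $B_1$ and $B_2$ are mapped into a common group. Every subset has a closure, and each pair in the closure is reached by finitely many additions and subtractions in rows and columns.

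\begin{definition}
A pair of $\Z Q$-modules $(B_1,B_2)$ is \emph{finitely linked} if there is a finite set $\cE$ such that the only $Q$-invariant closed set containing $\cE$ is $B_1\times B_2$.
\end{definition}

\begin{lemma}\label{devissage}
Let $B_1'$ be a submodule of $B_1$. If $(B_1',B_2)$ and $(B_1/B_1',B_2)$ are finitely linked, so is $(B_1,B_2)$. The same holds in the second variable.
\end{lemma}
\begin{proof}
An invariant closed set containing the first finite set contains $B_1'\times B_2$. It is therefore the preimage of an invariant closed subset of $B_1/B_1'\times B_2$. Now add lifts of the second finite set.
\end{proof}

The next statement is a form of the geometric lemma of Bieri and Strebel.

\begin{lemma}\label{geom}
Let $H$ be finitely generated, let $H_1\supseteq[H,H]$ be a subgroup, and let $x_1,x_2$ be elements of $\Z H$-modules. Suppose that for every character $\chi$ of $H/H_1$, either $\chi$ is good for $x_1$ or $-\chi$ is good for $x_2$. Then there is a finite set $Y\subseteq H$ with the following property: an $H$-invariant closed set which contains $(x_1,hx_2)$ for all $h\in H_1Y$ contains it for all $h\in H$.
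\end{lemma}
\begin{proof}
Let $\pi$ map $H/H_1$, with finite kernel, onto a lattice in a Euclidean space. For each unit vector $u$ there is a finite set $S\subseteq H$ such that one of the following holds:
\begin{itemize}
\item $x_1\in\sum_{s\in S}\Z sx_1$ and $\langle u,\pi s\rangle>0$ on $S$;
\item $x_2\in\sum_{s\in S}\Z sx_2$ and $\langle u,\pi s\rangle<0$ on $S$.
\end{itemize}
By compactness, finitely many sets $S$ suffice, with the scalar products bounded away from $0$.

Let $|\pi h|$ be large and take $u=\pi h/|\pi h|$. In the first case, $(x_1,hx_2)$ belongs to the closed set as soon as the pairs $(x_1,s^{-1}hx_2)$ do, and $|\pi(s^{-1}h)|<|\pi h|$. In the second case the same is true with $hs$ in place of $s^{-1}h$. The lemma follows by induction on $|\pi h|$.
\end{proof}

\begin{proposition}\label{linked}
A tame pair of prime $\Z\Gamma$-modules is finitely linked. Hence if $A$ is tame, $(A,A)$ is finitely linked.
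\end{proposition}
\begin{proof}
An invariant closed set $\cC$ is everything if it contains $(b_1,gb_2)$ for all $g\in\Gamma$. By Lemma \ref{geom}, it is enough to have this for $g$ in finitely many cosets $Wy$.

A character of $W/N$ is invariant under conjugation by $\Gamma$, so it is good for $yb_2$ exactly when it is good for $b_2$. Lemma \ref{geom} therefore applies to $N\le W$ and the pair $(b_1,yb_2)$. This leaves finitely many cosets of $N$.

Finally, $K_1K_2$ has finite index in $N$, and $(b_1,k_1k_2x)=k_1\cdot(b_1,x)$ for $k_i\in K_i$ and $x\in B_2$. So finitely many $g$ suffice. The last assertion follows from Lemma \ref{devissage}.
\end{proof}

\subsection{From finite linkage to a finite presentation}\label{ssec:fp}
Theorem \ref{suff} follows from Proposition \ref{linked} and the next result.

\begin{theorem}\label{transfer}
Let $G$ be in standard form. If $(A,A)$ is finitely linked, then $G$ is finitely presentable.
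\end{theorem}

\begin{proof}
We construct a finitely presented group $P$ which maps onto $G$ and is abelian-by-polycyclic. As $P$ satisfies max-n, this proves the theorem.

\smallskip\noindent\emph{Step 1: straight words.}
Identify the real Malcev completion of $\Gamma$ with its Lie algebra $\R^n\oplus\R^d$, so that
\[
(v,t)(v',t')=(v+v',\,t+t'+\tfrac12[v,v']).
\]
We arrange that the $v$-coordinates of $\Gamma$ form $\Z^n$ and that $C=\{0\}\times\Z^d$. We use $\ell^1$-norms on the two factors and fix a left invariant Riemannian metric. Scalar multiples $\tau\xi$ are taken in the Lie algebra.

Fix a finite symmetric generating set $\cS$ of $G$. It is to contain lifts of the standard bases of $\Gamma/C$ and $C$, and a subset $\cF\subseteq F$ generating $F/A$. We view a word in $\cS$ as a path from $1$ in the Cayley graph of $\Gamma$. A \emph{loop} is a word which is trivial in $\Gamma$.

Fix a large constant $\kappa$. A word with vertices $g_0,\dots,g_m$ is \emph{straight} if there are $\xi$ and $0=\tau_0\le\dots\le\tau_m$ such that each $g_i$ is within $\kappa$ of $\tau_i\xi$. Prefixes of straight words are straight, and every element of $\Gamma$ is the endpoint of a straight word.

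There is a finite set $\cR$ of loops with the following property.
\begin{quote}
$(*)$ Every loop $\ell$ is freely equal to a product of words $wrw^{-1}$, where $r\in\cR$ and $w$ is a straight word which stays at uniformly bounded distance from the cone over $\ell$ with apex $1$.
\end{quote}
Indeed, extend $\ell$ to a continuous loop $\gamma$, and cut the homotopy $(\sigma,\tau)\mapsto\tau\gamma(\sigma)$ into a grid of squares whose images have diameter at most $1$. Replace grid vertices by nearby points of $\Gamma$ and grid edges by paths of bounded length, keeping $\ell$ on the boundary. Then $\ell$ is the product of the boundaries of the squares, conjugated by radial paths. These paths are straight if $\kappa$ is large enough.

\smallskip\noindent\emph{Step 2: the group $P$.}
Let $\cE$ be the finite set given by finite linkage. Let $L$ be the subgroup of $F$ generated by $\cF$, $\cR$, the elements $sfs^{-1}$ with $s\in\cS$ and $f\in\cF$, and the coordinates of the pairs in $\cE$. It is finitely generated and nilpotent. So $T=L\cap A$ is finitely generated, and $L=\langle\cF\rangle T$. Represent generators of $T$ by loops.

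The group $P$ is generated by $\cS$, subject to finitely many relations that hold in $G$. Any finite set of loops generates a finitely presentable subgroup of $G$, because $F$ is nilpotent. We may therefore require that the subgroup of $P$ generated by this set embed in $G$. We do this three times.

The first time, we use the generators of $L$ and $T$ just listed, and from now on we regard $L$ and $T$ as subgroups of $P$. Let $X$ be the set of words $w$ such that $T$ commutes with $wTw^{-1}$ in $P$.

In module notation, the closure of $\bigcup_{h\in G}hT\times hT$ is $A\times A$. Applying the automorphism $(x,y)\mapsto(x,sy)$, we see that the same is true of $\bigcup_h hT\times shT$, for each $s\in\cS$. As $T$ is finitely generated, there is a finite set $Y$ of words such that, for each $s$, the set $T\times T$ lies in the closure of $\bigcup_{h\in Y}hT\times shT$. This closure can be formed inside $A_0\times A_0$, for a finitely generated subgroup $A_0$ of $A$.

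The second time, we use loops generating $A_0$, among them the generators of $T$ and their conjugates by $h$ and $sh$ for $h\in Y$, $s\in\cS$. Then $A_0$ is a subgroup of $P$. For any word $w$, the pairs $(a,a')$ such that $a$ commutes with $wa'w^{-1}$ form a closed subset of $A_0\times A_0$. Hence, for every $s\in\cS$,
\begin{equation}\label{rule}
h^{-1}wsh\in X\ \text{ for all }h\in Y\quad\Longrightarrow\quad w\in X.
\end{equation}

Now choose $K$ large, then $\rho_0$ large, and define the convex sets
\[
\cB(\rho)=\{(v,t)\mid |v|\le\rho,\ |t|\le K\rho^2\}.
\]
Let $(H_\rho)$ be the statement that every straight word ending in $\cB(\rho)$ belongs to $X$.

The straight words ending in $\cB(\rho_0)$ stay in a finite connected subgraph. The third time, we use generators of its fundamental group, together with the conjugates of the generators of $T$ by one path to each vertex. This ensures $(H_{\rho_0})$.

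In the next three steps we assume $(H_\rho)$ with $\rho\ge\rho_0$, and prove $(H_{1.1\rho})$.

\smallskip\noindent\emph{Step 3: loops in $\cB(0.99\rho)$ normalize $T$.}
By $(*)$ and convexity, such a loop is a product of elements of groups $wLw^{-1}$, with $w$ straight and contained in $\cB(\rho)$. All prefixes $w_i$ of $w$ lie in $X$. Since $L=\langle\cF\rangle T$ and $s\cF s^{-1}\subseteq L$, we have
\[
w_{i+1}Lw_{i+1}^{-1}\subseteq w_iLw_i^{-1}\cdot w_{i+1}Tw_{i+1}^{-1}.
\]
By induction on $i$, the group $wLw^{-1}$ normalizes $T$. It follows that $X$ is stable under left and right multiplication by loops in $\cB(0.99\rho)$.

\smallskip\noindent\emph{Step 4: independence of the path.}
Put $U=\cB(\rho/100)$ and let $g\in\Gamma\cap\cB(1.3\rho)$. Call a word ending at $g$ \emph{nearly straight} if it has the form $w_1w_2$, where the path stays in $([0,\frac12]g)U$ while reading $w_1$, is then in $(\frac12g)U$, and stays in $([\frac12,1]g)U$ while reading $w_2$.

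Let $w_1w_2$ and $w_1'w_2'$ be two such words. Join their middle vertices by a path $c$ inside $(\frac12g)\cB(\rho/50)$. Then
\[
w_1w_2=(w_1cw_1'^{-1})\cdot w_1'w_2'\cdot(w_2'^{-1}c^{-1}w_2).
\]
The outer factors are loops. Read from $1$, they stay in $([-\frac12,\frac12]g)\cB(\rho/50)$. On this set $|v|\le0.67\rho$ and $|t|\le0.85K\rho^2+O(\rho^2)$, so it lies in $\cB(0.99\rho)$. By Step 3, either all nearly straight words ending at $g$ belong to $X$, or none does.

Let $\bar X$ be the set of those $g\in\Gamma\cap\cB(1.3\rho)$ for which they all do. It contains $1$. Let $w$ be a straight word ending at $g$, and let $h\in Y$, $s\in\cS$. The vertices of $w$ and of $h^{-1}wsh$ deviate from the segments to their respective endpoints by $O(1)$ in $v$ and $O(\rho)$ in $t$. So both words are nearly straight, provided their endpoints lie in $\cB(1.3\rho)$. Now \eqref{rule} gives, for $g\in\Gamma\cap\cB(1.3\rho)$,
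\begin{equation}\label{rule2}
h^{-1}gsh\in\bar X\ \text{ for all }h\in Y\quad\Longrightarrow\quad g\in\bar X.
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
If $g\in C$ and $s$ lifts an element of $C$, conjugation by $h$ has no effect in \eqref{rule2}. Induction on $|t|$ shows that $C\cap\cB(1.3\rho)\subseteq\bar X$.

Let $g=(v,t)\in\Gamma\cap\cB(1.1\rho)$ with $v\neq0$. Choose $s$ so that the passage from $g$ to $h^{-1}gsh$ lowers $|v|$ by $1$. It changes $t$ by $O(\rho)$, with a constant independent of $K$. After at most $1.1\rho$ such moves we are in $C$, and throughout
\[
|t|\le1.21K\rho^2+O(\rho^2)\le K(1.3\rho)^2.
\]
So $g\in\bar X$ by \eqref{rule2}, and $(H_{1.1\rho})$ holds.

Thus all straight words lie in $X$, and all loops normalize $T$. Hence all words lie in $X$, and the normal closure of $T$ in $P$ is abelian. Modulo this normal closure, the image of $L$ is normal, and the further quotient by it is $\Gamma$, by $(*)$. So $P$ is abelian-by-polycyclic.
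\end{proof}

\section{Tensor products of prime modules}

\subsection{Induced submodules over a quantum torus}
Let $L$ be a field and $\Lambda$ a finitely generated free abelian group. Let $\cA=L*\Lambda$ be a twisted group algebra in which $L$ is central. Monomials satisfy $ef=\lambda(e,f)fe$, for an alternating pairing $\lambda\colon\Lambda\times\Lambda\to L^\times$. For each subgroup $\Omega$, the subalgebra $L*\Omega$ is a noetherian domain normalized by all monomials. So the $(L*\Omega)$-torsion elements of an $\cA$-module form an $\cA$-submodule.

\begin{lemma}\label{torus}
Let $\Lambda_0\le\Lambda_1\le\Lambda$ with $\Lambda_1/\Lambda_0$ torsion-free, and let $U\le L^\times$ be generated by $\lambda(\Lambda_1,\Lambda_1)$. Assume that every $e\in\Lambda_1$ with $\lambda(e,\Lambda)\subseteq U$ lies in $\Lambda_0$. Let $V$ be a non-zero $\cA$-module which is finitely generated over $L*\Lambda_1$. Then there is a non-zero $m\in V$ such that the sum of the translates $\gamma\,(L*\Lambda_0)m$, for $\gamma\in\Lambda_1/\Lambda_0$, is direct.
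\end{lemma}

\begin{proof}
Choose a basis $I_1$ of $\Lambda_1$ containing a basis $I_0$ of $\Lambda_0$. For $J\subseteq I_1$, put $\cA_J=L*\langle J\rangle$ and let $\cD_J$ be its division ring of fractions. After replacing $V$ by a non-zero $\cA$-submodule finitely many times, we may assume that over each $\cA_J$ it is either torsion or torsion-free. Call $J$ \emph{free} in the second case.

Suppose $J$ is a maximal free subset of $I\subseteq I_1$. We claim that every finite subset of $\cD_J\otimes_{\cA_J}V$ lies in a finite-dimensional $\cD_J$-subspace stable under $\langle I\rangle$. Indeed, for $x\in I\smallsetminus J$, every vector is torsion over $\cD_J[x^{\pm1}]$. So if $V_1$ is finite-dimensional, then $\sum_{j\in\Z}x^jV_1$ is too, and it is stable under $x$ and under every monomial that stabilizes $V_1$. Treating the elements $x$ in turn proves the claim.

Let $J_0$ be a maximal free subset of $I_0$, and let $J\supseteq J_0$ be a maximal free subset of $I_1$. By the claim, $\cD_J\otimes V$ has finite dimension $r\ge1$. Every monomial $e$ of $\cA$ acts on this space as a semilinear bijection. Fix a basis, and let $d(e)$ be the Dieudonn\'e determinant of the matrix of $e$. It lies in the abelianization of $\cD_J^\times$. The relation $ef=\lambda(e,f)fe$ gives
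\begin{equation}\label{det}
d(e)\cdot{}^{e}d(f)=\lambda(e,f)^r\,d(f)\cdot{}^{f}d(e),
\end{equation}
where the left exponents denote conjugation.

Order the group $\langle J\rangle$. Taking leading terms is a homomorphism from $\cD_J^\times$ to the group of monomials of $\cA_J$, and it commutes with conjugation by monomials of $\cA$. Modulo $U$ the target is abelian. So $d(e)$ has a well-defined leading term modulo $U$; let $s(e)\in\langle J\rangle$ be its exponent. Writing $\Lambda$ additively, we obtain from \eqref{det}
\[
\lambda(e,s(f))\equiv\lambda(re-s(e),f)\pmod U\qquad(e,f\in\Lambda).
\]
If $e\in\Lambda_1$, the left side lies in $U$ for all $f$, and so $re-s(e)\in\Lambda_0$. For $e\in I_1\smallsetminus I_0$, this forces $e\in J$. Therefore $J=J_0\cup(I_1\smallsetminus I_0)$.

By the claim again, $\cD_{J_0}\otimes V$ has a non-zero finite-dimensional subspace $V_0$ stable under $\Lambda_0$. Take one of least dimension. Its translates $\gamma V_0$, for $\gamma\in\langle I_1\smallsetminus I_0\rangle\cong\Z^q$, are simple modules over the ring generated by $\cD_{J_0}$ and $L*\Lambda_0$.

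Suppose their sum is not direct. Then one translate lies in the sum of finitely many lexicographically smaller ones. Translating this inclusion, we find that the sum over a cube of side $j$ has dimension $O(j^{q-1})$. But if $0\neq m\in V_0\cap V$, the vectors $\gamma m$ are linearly independent over $\cD_{J_0}$, because $J$ is free. This is a contradiction. So the sum is direct, and $m$ is as required.
\end{proof}

\subsection{Descent of finite generation}\label{ssec:descent}
From now on $k=\mathbf F_p$. Let $B_1,B_2$ be prime $k\Gamma$-modules, with $K_i$, $N$ and $W$ as in Definition \ref{def:tame}. The space $M=B_1\otimes_kB_2$ is a module over $E=\Gamma\times\Gamma$. For $H\le\Gamma$, we write $\Delta H$ for its diagonal copy in $E$.

Let $R_i$ be the image of $kC$ in $\operatorname{End}B_i$, and put $R=R_1\otimes_kR_2$. As $k$ is perfect, $R$ is reduced, so its total ring of fractions $\cL$ is a finite product of fields. Each $R_i$ embeds in each of these fields. The module $M$ embeds in a free module over $\operatorname{Frac}R_1\otimes\operatorname{Frac}R_2$, and hence in $\cL\otimes_RM$. Similarly:
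\begin{quote}
$(**)$ If $r_1\in R_1$ and $r_2\in R_2$ are transcendental over $k$, then $R$ is torsion-free over $k[r_1]\otimes k[r_2]$.
\end{quote}
Thus if units $r_1\in R_1$ and $r_2\in R_2$ have the same image in one of the fields, they are algebraic over $k$ and so have finite order.

\begin{proposition}\label{key}
Let $S$ be a noetherian subring of $\cL$. If $SM$ is finitely generated over $S[\Delta\Gamma]$, then for every $m\in M$ the module $S[W\times W]m$ is finitely generated over $S[\Delta W]$.
\end{proposition}

\begin{proof}
It suffices to prove this for the image of $m$ in $V=L\otimes_RM$, where $L$ is one of the factors of $\cL$. Call an element $m$ of a quotient of the $L[E]$-module $V$ \emph{small} if $S[W\times W]m$ is finitely generated over $S[\Delta W]$.

The group $H=\Delta W\cdot(N\times N)$ is normal in $E$. Its subgroup $\Delta W\cdot(K_1\times K_2)$ has finite index, and $K_1\times K_2$ acts trivially. So smallness can be tested over $S[H]$ instead. Since $S[H]$ and $S[W\times W]$ are noetherian, the small elements form an $L[E]$-submodule, and the quotient by it has no non-zero small element. We therefore need only find a non-zero small element in every non-zero quotient $\bar V$ of $V$.

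The group $C\times C$ acts on $\bar V$ by scalars. So $\bar V$ is a module over a twisted group algebra $L*\Lambda$, where $\Lambda=E/(C\times C)$. Let $\Lambda_0$ and $\Lambda_1$ be the images in $\Lambda$ of $W\times W$ and $D=\Delta\Gamma\cdot(W\times W)$. Then $\Lambda_1/\Lambda_0\cong\Gamma/W$ is torsion-free, and $\bar V$ is finitely generated over $L*\Lambda_1$.

We check the remaining hypothesis of Lemma \ref{torus}. As $[D,D]\subseteq\Delta C\cdot(N\times N)$, every element of $U$ has a power in the image of $\Delta C$. Let $e=(\gamma w,\gamma w')\in D$, with $w,w'\in W$, and suppose $\lambda(e,\Lambda)\subseteq U$. Pair $e$ with $(g,1)$, for $g\in\Gamma$. We find $j\ge1$ and $c\in C$ such that $([\gamma,g]^j,1)$ and $(c,c)$ have the same image in $L$. By the remark following $(**)$, the element $[\gamma,g]^jc^{-1}$ has finite order in $R_1$, and $c$ has finite order in $R_2$. So both lie in $N$, and hence $[\gamma,g]\in N$. As $g$ is arbitrary, $\gamma\in W$.

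Lemma \ref{torus} now provides a non-zero $m\in\bar V$. After multiplying it by a scalar, we may assume that it lies in the image $\bar M$ of $SM$. The $S[\Delta\Gamma]$-submodule of $\bar M$ generated by $S[W\times W]m$ is finitely generated, because $\bar M$ is noetherian. It is induced from the $S[\Delta W]$-module $S[W\times W]m$. The latter is therefore finitely generated, and $m$ is small.
\end{proof}

\section{Infinite presentability and condensation}

\subsection{Chains of submodules}
We keep the notation of \S\ref{ssec:descent}.

\begin{lemma}\label{layers}
Let $H\le\Gamma$, and let $\chi$ be a character of $H$ such that $\chi$ is bad for $b_1$ and $-\chi$ is bad for $b_2$. For $r\in\R$, let $M_r$ be the $k[\Delta H]$-module spanned by the tensors $ub_1\otimes wb_2$ with $u,w\in H$ and $\chi(w)-\chi(u)<r$. Let $g\in H$. Then:
\begin{enumerate}[(1)]
\item $b_1\otimes gb_2\notin M_{\chi(g)}$;
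\item if $c\in C\cap H$ and $\chi(c)\ne0$, then $f(c)(b_1\otimes gb_2)\notin M_{\chi(g)}$ for every non-zero polynomial $f$, where $c$ acts diagonally.
\end{enumerate}
\end{lemma}
\begin{proof}
By badness, there is a linear form $\phi$ on $B_1$ with $\phi(b_1)=1$ and $\phi(ub_1)=0$ whenever $\chi(u)>0$. There is also a linear form $\psi$ on $B_2$ with $\psi(gb_2)=1$ and $\psi(wb_2)=0$ whenever $\chi(w)<\chi(g)$.

The form $\phi\otimes\psi$ vanishes on $M_{\chi(g)}$ but not on $b_1\otimes gb_2$, which proves (1). It also vanishes on $c^ib_1\otimes c^igb_2$ for all $i\ne0$. This proves (2), as we may divide $f$ by a power of the variable and assume $f(0)\neq0$.
\end{proof}

The next lemma produces an independent family in the sense of \cite{BCGS}.

\begin{lemma}\label{indep}
Let $V$ be a $k\Gamma$-module and let $1\neq c\in C$. If $k(c)\otimes_{k[c]}V$ is not finitely generated over $k(c)[\Gamma]$, then $V$ has a dense chain.
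\end{lemma}
\begin{proof}
Choose $x_1,x_2,\ldots\in V$ such that, with $V_j=\sum_{i\le j}k\Gamma x_i$, no factor $V_j/V_{j-1}$ is $k[c]$-torsion. By generic freeness, there are distinct monic irreducible $f_j\in k[c]$ with $V_j\ne V_{j-1}+f_jV_j$.

We choose elements $y_m=g_mx_m$ inductively, with $g_m$ a product of powers of $f_1,\dots,f_{m-1}$, so that
\[
y_j\notin X_{j,m}:=k\Gamma f_jy_j+\sum_{i\le m,\ i\ne j}k\Gamma y_i\qquad(j\le m).
\]
For $j=m$ this is automatic, since $y_m$ generates $V_m/(V_{m-1}+f_mV_m)$. Let $j<m$. In the noetherian module $V_m/X_{j,m-1}$, the class of $y_j$ is a non-zero element of the kernel of $f_j$. For large $e$, this kernel meets the image of $f_j^e$ trivially. So it suffices to take $g_m$ divisible by $f_j^e$.

No $y_j$ lies in the submodule generated by the others. Thus the power set of a countably infinite set, and with it the chain $\Q$, embeds in the lattice of submodules of $V$.
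\end{proof}

\begin{proposition}\label{nontame}
Suppose $(B_1,B_2)$ is not tame. Then $M$ is not finitely generated over $k[\Delta\Gamma]$. Moreover, either $M$ has a dense chain of $k[\Delta\Gamma]$-submodules, or there is an epimorphism $\chi\colon\Gamma\epi\Z$ such that $\chi$ is bad for $b_1$ and $-\chi$ is bad for $b_2$.
\end{proposition}
\begin{proof}
Suppose first that $(b_1,b_2)$ is not tame over $\Gamma$, and let $\chi$ witness this. By Lemma \ref{layers}(1), the modules $M_r$ with $r\in\chi(\Gamma)$ form a strictly increasing chain with union $M$. So $M$ is not finitely generated. If $\chi(\Gamma)$ is not cyclic, the chain is dense; otherwise we rescale $\chi$.

Now suppose that $(b_1,b_2)$ is tame over $\Gamma$, and let $\chi$ be a character of $W$ as in Lemma \ref{layers}. The union of the $M_r$ is $M'=k[W\times W](b_1\otimes b_2)$.

We show that $\chi(C)\neq0$. For any submodule of $M$, the pairs $(x,y)$ such that $x\otimes y$ lies in it form an invariant closed set. So Lemma \ref{geom}, applied to $C\le\Gamma$, shows that $M$ is finitely generated over $R[\Delta\Gamma]$. By Proposition \ref{key} with $S=R$, the module $M'$ is finitely generated over $R[\Delta W]$. If $\chi$ vanished on $C$, each $M_r$ would be an $R[\Delta W]$-submodule, contradicting Lemma \ref{layers}(1).

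Take $c\in C$ with $\chi(c)\ne0$. It has infinite order on each $B_i$, since otherwise an equation $b_i=c^{\pm j}b_i$ would make both $\chi$ and $-\chi$ good for $b_i$. So $c$ is transcendental in $R_1$ and in $R_2$. By $(**)$, its diagonal action gives a subfield $S=k(c)$ of $\cL$.

By Lemma \ref{layers}(2), $SM'$ is not finitely generated over $S[\Delta W]$. By Proposition \ref{key}, $SM$ is not finitely generated over $S[\Delta\Gamma]$. Lemma \ref{indep} now gives a dense chain in $M$, which is therefore not finitely generated either.
\end{proof}

\subsection{Exterior squares}

\begin{lemma}\label{square}
Let $G$ be in standard form, with $A$ a $p$-group. Let $\mathfrak X$ be a class of $\Z Q$-modules which contains the finite modules and is closed under submodules, quotients and extensions. If $\ext A\in\mathfrak X$, then $B_1\otimes B_2\in\mathfrak X$ for all sections $B_1,B_2$ of $A$ of exponent $p$.
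\end{lemma}
\begin{proof}
Put $\bar A=A/pA$. The group $A$ has finite exponent, and each $p^iA/p^{i+1}A$ is a quotient of $\bar A$. So it suffices to show that $\bar A\otimes\bar A\in\mathfrak X$.

Take a series of $\bar A$ with prime factors. The module $\ext\bar A$ lies in $\mathfrak X$ and is filtered by the exterior squares of the factors and the tensor products of distinct factors. It remains to deal with $B\otimes B$, for an infinite prime factor $B$.

The image of $\Gamma$ in $\operatorname{Aut}B$ is infinite, so it has a central element $c$ of infinite order. Then $c$ is transcendental over $k$, and $B$ is torsion-free over $k[c]$. Consider the module homomorphism
\[
B\otimes B\to\ext B\oplus\ext B,\qquad x\otimes y\mapsto(x\wedge y,\ cx\wedge y).
\]
If $\xi$ is in its kernel, then $\xi$ and $(c\otimes1)\xi$ are symmetric tensors, so $(c\otimes1-1\otimes c)\xi=0$. As $B\otimes B$ is torsion-free over $k[c]\otimes k[c]$, we get $\xi=0$. Hence $B\otimes B\in\mathfrak X$.
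\end{proof}

\subsection{Proof of Theorem \ref{dich}}\label{ssec:conclusion}
Let $G_1$ be a normal subgroup of finite index in standard form, containing $A$.

Implication (iv)$\Rightarrow$(i) is Theorem \ref{suff}, and (i)$\Rightarrow$(ii) is standard. If (ii) holds, then $\ext A=H_2(A,\Z)=H_2(G,\Z Q)$ is a section of a finitely generated free module over the noetherian ring $\Z Q$. This gives (iii).

Assume (iii), and apply Lemma \ref{square} to $G_1$ and the class of finitely generated modules. By Proposition \ref{nontame}, any two factors of any prime series form a tame pair, whatever the chosen generators. This gives (iv).

If (i) holds, the marked quotients of $G$ form a neighbourhood of $G$, which is countable by max-n. This gives (v).

Extrinsic condensation implies condensation \cite[Lem.~5.1]{BCGS}. It therefore remains to show that $G$ is of extrinsic condensation when (iv) fails. Let $(B_1,B_2)$ be a pair of prime factors which is not tame. Let $P\epi G$ be an epimorphism with kernel $K$, where $P$ is finitely presentable. We go through the two cases of Proposition \ref{nontame}.

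\smallskip\noindent\emph{Case 1: $B_1\otimes B_2$ has a dense chain.}
By Lemma \ref{square} and \S\ref{ssec:dense}, the $\Z Q$-module $\ext A$ has a dense chain, and so does its quotient by any finitely generated submodule. Let $P_1$ be the kernel of $P\epi Q$. There is an exact sequence of $\Z Q$-modules
\[
H_2(P_1,\Z)\longrightarrow\ext A\longrightarrow K/[P_1,K].
\]
Its first term equals $H_2(P,\Z Q)$ and so is finitely generated. Thus $K/[P_1,K]$ has uncountably many submodules, and $K$ contains uncountably many normal subgroups of $P$.

\smallskip\noindent\emph{Case 2: there is $\chi\colon G_1\epi\Z$, factoring through $\Gamma$, with $\chi$ bad for $b_1$ and $-\chi$ bad for $b_2$.}
We claim that $\chi$ does not split over a finitely generated subgroup. As $G_1$ is soluble, such a splitting would be an ascending HNN-extension. There would be a finitely generated subgroup $H$ and an element $t$ with
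\[
\chi(t)=\pm1,\qquad tHt^{-1}\le H,\qquad \ker\chi=\bigcup\nolimits_j t^{-j}Ht^j.
\]
Let $x\in A$. After conjugating $H$ by a power of $t$, we may assume that $x\in A\cap H$. This is a noetherian $\Z H$-module stable under $t$, so $t^mx\in\sum_{0\le j<m}\Z Ht^jx$ for some $m$. Hence the character $-\chi(t)\chi$ is good for every element of $A$, and therefore for both $b_1$ and $b_2$. This is a contradiction.

By \cite[Cor.~6.3]{BCGS}, a finitely generated group with an epimorphism onto $\Z$ that does not split over a finitely generated subgroup is \emph{largely related}: the kernel of any epimorphism onto it from a finitely presentable group has a non-abelian free quotient. So $G_1$ is largely related. The preimage of $G_1$ in $P$ is finitely presentable and maps onto $G_1$ with kernel $K$. Hence $G$ is largely related too, and so of extrinsic condensation by \cite[Prop.~5.10]{BCGS}. \qed

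\subsection{Examples}

\begin{example}\label{ex1}
Let $\Gamma=\langle x,y\rangle$ be the Heisenberg group, with $z=[x,y]$. Let $B=k\Gamma/k\Gamma(1+x+y)$, with canonical generator $b$.

For irreducible $f\in k[z^{\pm1}]$, the ring $k\Gamma/(f)$ is a domain in which $1+x+y\neq0$. So $B$ is torsion-free over $k[z^{\pm1}]$. As the quantum torus $k(z)*\Z^2$ is a simple ring, $B$ is prime.

If a character $\chi$ of $\Gamma$ is bad for $b$, the minimum of $0,\chi(x),\chi(y)$ is attained at least twice. This cannot happen for both $\chi$ and $-\chi$, so $(b,b)$ is tame over $\Gamma$. On the other hand $W=\langle z\rangle$, and every character of $W$ is bad for $b$. Thus $B\rtimes\Gamma$ is an infinitely presented condensation group, although it passes the test that is decisive for metabelian groups.
\end{example}

\begin{example}
Replace $\Gamma$ by $\Gamma\times\langle w\rangle$, and let $w$ act on $B'=B[(1+z)^{-1}]$ as $-1-z$. Then $B'$ is prime and $W=\langle z,w\rangle$. The relators $1+x+y$ and $1+z+w$ show that $(b,b)$ is tame both over $\Gamma\times\langle w\rangle$ and over $W$. So every extension of $B'$ by $\Gamma\times\langle w\rangle$ is finitely presentable. The split extension is of the kind studied in \cite{RoSt82,Str12}.
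\end{example}

\end{document}
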